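\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\Int}{\mathrm{int}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{How far Heegaard genus can exceed rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge1$ we construct a closed hyperbolic 3-manifold of rank $2n+2$ and Heegaard genus at least $3n+2$. We also show that the genus of a closed hyperbolic 3-manifold is bounded in terms of its rank $r$, linearly for non-Haken manifolds and exponentially in general. Both bounds come from a sweepout of area at most $4\pi(r-1)+\epsilon$. The sweepout also bounds the radius of an embedded ball and shows that congruence towers have positive rank gradient.
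\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sintro}

Let $M$ be a compact orientable 3-manifold with empty or connected boundary. We write $g(M)$ for its Heegaard genus and $r(M)$ for its rank, the least size of a generating set of $\pi_1(M)$. A handlebody of a Heegaard splitting carries the whole group, so $r(M)\le g(M)$. Waldhausen asked whether equality always holds.

Boileau and Zieschang \cite{BZ} found Seifert fibered counterexamples, and Schultens and Weidmann \cite{SW} found graph manifolds with $g-r$ arbitrarily large. Li \cite{Li} proved that $g-r$ is also unbounded among closed hyperbolic 3-manifolds. The smallest example he describes has rank 10 and genus 11, and his larger discrepancies come from boundary connected sums, which keep the ratio $11/10$. He asked how small the rank of a hyperbolic counterexample can be, and how small $r/g$ can be. Our first theorem improves both numbers.

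\begin{theorem}\label{Texample}
For every $n\ge1$ there is a closed orientable hyperbolic 3-manifold $M_n$ with $r(M_n)=2n+2$ and $g(M_n)\ge 3n+2$.
\end{theorem}

Thus rank and genus differ already in rank four, and $g/r$ can exceed any number less than $3/2$.

The strongest conceivable form of Li's theorem would give unbounded genus at bounded rank. Biringer and Souto \cite{BS} ruled this out under a lower bound on the injectivity radius. Zevenbergen \cite{Z} ruled it out for closed arithmetic manifolds and records the general question as open. We rule it out in general.

\begin{theorem}\label{Tbound}
There is a constant $C$ such that the following hold for every closed orientable hyperbolic 3-manifold $M$ of rank $r$.
\begin{enumerate}
\item $M$ has a generalized Heegaard splitting with incompressible thin levels in which every level has total genus at most $Cr$. In particular, $g(M)\le Cr$ if $M$ is non-Haken.
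\item $g(M)\le C^r$.
\end{enumerate}
\end{theorem}

We do not obtain a linear bound for Haken manifolds, so we do not decide whether $g/r$ is bounded.

Theorem~\ref{Tbound} rests on the following statement, in which $\Per$ denotes perimeter, that is, boundary area.

\begin{theorem}\label{Tsweep}
Let $M$ be a closed orientable hyperbolic 3-manifold of rank $r$, and let $\epsilon>0$. There are compact sets $\emptyset=\Omega_0\subset\Omega_1\subset\dots\subset\Omega_k=M$ such that, for all $j$,
$$\Per(\Omega_j)\le4\pi(r-1)+\epsilon\qquad\text{and}\qquad\vol(\Omega_{j+1}-\Omega_j)\le\epsilon.$$
\end{theorem}

\begin{corollary}\label{Cgeom}
Let $M$ and $r$ be as above.
\begin{enumerate}
\item The Cheeger constant of $M$ is at most $8\pi(r-1)/\vol(M)$.
\item If a hyperbolic ball of radius $R$ embeds in $M$, then $\cosh R\le 2r-1$.
\item If $M$ is arithmetic, then its congruence towers have positive rank gradient, and $\pi_1(M)$ does not have fixed price.
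\end{enumerate}
\end{corollary}

With genus in place of rank, inequalities of the forms (1) and (2) are due to Lackenby \cite{La} and to Bachman, Cooper and White \cite{BCW}. McMullen conjectured that rank bounds $R$, and the thick case is in \cite{BS}. The connection between rank, genus and fixed price is due to Ab\'ert and Nikolov \cite{AN}. A group without fixed price, of a different kind, was recently given in \cite{O}.

We outline the proofs. For Theorem~\ref{Texample} we attach a genus two handlebody to one of Li's building blocks along three parallel annuli. A generator is saved by Li's device of making one element serve two purposes. The order of the annuli prevents a Heegaard splitting from doing the same, and we detect this in the fundamental group relative to the boundary. Two of the four generators can be drilled out and supplied by a neighboring copy. Each further copy then costs two generators and three handles.

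For Theorem~\ref{Tsweep} we grow a geodesic rose with $r$ petals into an \emph{immersed} region that eventually covers $M$. Sheets are identified only when the map would otherwise fail to be an immersion, as in Stallings' folding of graphs \cite{St}. This keeps the rank at most $r$. The boundary of the region is a minimal surface except where it rests on geodesic pieces, so the Gauss--Bonnet formula bounds its area.

Section~\ref{Sprelim} collects quoted results. The basic example is built in section~\ref{SV}, and Theorem~\ref{Texample} is proved in section~\ref{Sgenus}. Sections~\ref{Sdomain} and~\ref{Ssweep}, which are independent of the example, prove Theorem~\ref{Tsweep} and its corollary. Theorem~\ref{Tbound} is proved in section~\ref{Sbound}, and section~\ref{Sopen} lists what remains open.

\section{Amalgamation, thin position and annuli}\label{Sprelim}

All 3-manifolds are orientable. The \emph{total genus} of a closed surface is the sum of the genera of its components.

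\begin{theorem}[Li \cite{L5}; see {\cite[section 2]{Li}}]\label{Tamal}
Let $V$ and $Z$ be compact irreducible 3-manifolds with connected boundaries of the same genus $b\ge2$. If the gluing map is sufficiently complicated, then $V\cup Z$ is irreducible, its incompressible tori can be isotoped off the gluing surface, and $g(V\cup Z)=g(V)+g(Z)-b$.
\end{theorem}

Any gluing map becomes sufficiently complicated after composition with any high enough power of a suitable pseudo-Anosov map.

\begin{theorem}[Scharlemann--Thompson \cite{ST}]\label{Tthin}
Suppose a closed irreducible 3-manifold is built one handle at a time so that every intermediate boundary has total genus at most $w$. Then it has a generalized Heegaard splitting with incompressible thin levels in which every level has total genus at most $2w$.
\end{theorem}

The factor 2 appears because thin position counts a component of genus $g\ge1$ as $2g-1$. The next statement is a standard consequence of the characteristic pair theorem.

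\begin{theorem}[Jaco--Shalen, Johannson \cite{JS,Jo}]\label{Tchar}
Let $Q$ be a compact irreducible 3-manifold with no $\Z^2$ in $\pi_1(Q)$, and let $F\subset\partial Q$ be a compact incompressible surface, possibly disconnected. Suppose two distinct components of the preimage of $F$ in the universal cover have a non-trivial common stabilizer $J$. Then, in each of the two corresponding components of $F$, the group $J$ is the fundamental group of an essential sub-surface, possibly an annulus. Some homeomorphism between these sub-surfaces induces the identity of $J$.
\end{theorem}

\section{The construction of $V$}\label{SV}

Our first piece is a special case of the manifold $X$ of \cite[section 4]{Li}. Let $K$ be the trefoil in 2-bridge position and let $\alpha$ be an upper bridge. Let $\beta_0$ be an arc in the bridge sphere that cobounds a bridge disk with $\alpha$. Let $\tau$ be the Dehn twist along an essential curve of the 4-punctured sphere whose slope differs from those of the two tangles. Put $\beta=\tau^{6k}(\beta_0)$ with $k$ large, so that $(K-\alpha)\cup\beta$ is a 2-bridge knot of determinant greater than 3.

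Let $X$ be the exterior of the graph $K\cup\beta$. Its boundary has genus two. Let $A\subset\partial X$ be an annulus whose core $x$ is a meridian of the edge $K-\alpha$.

\begin{lemma}\label{LX}
\begin{enumerate}
\item There is a homomorphism $\rho$ from $\pi_1(X)$ onto the alternating group $\mathfrak A_4$ such that $\rho(\pi_1(\partial X))=\langle\rho(x)\rangle$ has order three.
\item $X$ is irreducible, $\partial X$ is incompressible, and $\pi_1(X)$ contains no $\Z^2$.
\item Two non-commuting elements of $\pi_1(X)$ freely generate a free group. Every root of a non-trivial element of $\langle x\rangle$ lies in $\langle x\rangle$.
\item There is a genus two handlebody $H\subset\Int(X)$ with the following property. The group $\pi_1(X-\Int H)$ is generated by the image of $\pi_1(\partial H)$, which contains $x$, together with one conjugate $h^{-1}xh$ of $x$ in this group.
\end{enumerate}
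\end{lemma}

\begin{proof}
(1) The trefoil group maps onto $\mathrm{PSL}_2(\Z/3)=\mathfrak A_4$, with meridians of order three. The peripheral subgroup has abelian image, which is therefore generated by a meridian. Let $\rho$ be the induced map on $\pi_1(X)$. The arc $\beta_0$ is homotopic into the peripheral torus, and $\beta$ is obtained from it by inserting sixth powers of loops. Since $\mathfrak A_4$ has exponent six, loops running over $\beta$ do not enlarge the peripheral image.

(2) By (1), $X$ is not a handlebody, so $\beta$ is not an unknotting tunnel. Both of Li's conditions on $\beta$ therefore hold. By \cite[Lemmas 4.1 and 4.2]{Li}, $X$ is irreducible, $\partial X$ is incompressible, and every closed incompressible surface in $X$ is peripheral. The torus theorem excludes $\Z^2$.

(3) By (2), a compact core for a non-cyclic subgroup has negative Euler characteristic. So the subgroup has deficiency at least two, and a 2-generator group of this kind is free by Magnus's theorem. Since $X$ is hyperbolizable, centralizers of non-trivial elements are cyclic. Also $x$ is primitive in $H_1(X)$. This gives the statement on roots.

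(4) The exterior of the lower tangle is a genus two handlebody. The meridians $x,y$ of its two strings form a basis, and a bridge disk $D$ meets $y$ once and misses $x$. Raising the bridge sphere past $\beta$ attaches a thickened pair of pants along one of its boundary annuli, which amounts to attaching a 1-handle away from $D$. We obtain a genus three handlebody $H'$, and $X$ is $H'$ with a 2-handle attached.

Let $H$ be $H'$ cut along $D$ and pushed into the interior. Then $H'-\Int H$ is $\partial H\times I$ with a 1-handle that $y$ crosses once and $x$ misses. Finally, $x$ and $y$ are parallel in $\partial X$, since both are meridians of $K-\alpha$.
\end{proof}

Our second piece is the exterior $P$ of a trivial 2-string tangle. Let $c_1,c_3$ be the meridians of the strings; they form a basis of $\pi_1(P)$. Let $c_2$ be a curve in the 4-holed sphere along which a 2-handle produces the trefoil exterior. Since the trefoil is a knot, the three curves cut $\partial P$ into two pairs of pants $S_1,S_2$, each adjacent to all three curves.

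Orient the curves as the boundary of $S_1$, so that $c_1+c_2+c_3=0$ in $H_1(P)$. In particular, the $c_j$ generate pairwise non-conjugate maximal cyclic subgroups. Since the trefoil exterior has incompressible boundary, $\partial P-c_2$ is incompressible in $P$.

Choose disjoint parallel annuli $A_1,A_2,A_3\subset A$, \emph{in this order}. Glue a neighborhood of $c_j$ to $A_j$, matching $c_j$ with $x$ as oriented curves, so that the result $V=X\cup P$ is orientable. The $A_j$ cut $\partial X$ into a twice-punctured torus $R_0$ and two annuli $R_1,R_2$, where $R_j$ lies between $A_j$ and $A_{j+1}$. Each $R_j$ joins $S_1$ to $S_2$. Hence $\partial V$ is connected and has genus three.

The group $G=\pi_1(V)$ is generated by $\pi_1(X)$, $\pi_1(P)$ and two loops $t_2,t_3$ in $A\cup P$, with relations
$$c_1=x,\qquad t_2c_2t_2^{-1}=x,\qquad t_3c_3t_3^{-1}=x.$$
It follows that $H_1(V)=\Z^3\oplus\Z/3$. Moreover, $\rho$ extends to $G$ by $\rho(c_j)=\rho(x)$ and $\rho(t_j)=1$.

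\begin{lemma}\label{Lrank}
The group $\pi_1(V-\Int H)$ is generated by the image of $\pi_1(\partial H)$ and two more elements.
\end{lemma}

\begin{proof}
We use the device of \cite[section 5]{Li}. The presentation above holds with $X-\Int H$ in place of $X$. Take the elements $t_3$ and $u=h^{-1}t_2$. The subgroup they generate with $\pi_1(\partial H)$ contains $c_1=x$ and $c_3=t_3^{-1}xt_3$, hence $\pi_1(P)$. So it contains $uc_2u^{-1}=h^{-1}xh$, hence $\pi_1(X-\Int H)$. It therefore contains $h$ and $t_2$.
\end{proof}

Let $T$ be the Bass--Serre tree dual to $A_1\cup A_2\cup A_3$. Its vertices are $X$-vertices and $P$-vertices, and we write $G_v$, $G_e$ for stabilizers. The properties of the $c_j$ and Lemma~\ref{LX}(3) give:
\begin{itemize}
\item[(a)] no non-trivial element fixes two edges at a $P$-vertex;
\item[(b)] an elliptic element has the same fixed set as each of its non-zero powers.
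\end{itemize}
By (a) and Lemma~\ref{LX}(2), $G$ contains no $\Z^2$. Also $V$ is irreducible, since it is a union of irreducible manifolds along incompressible annuli.

\section{The Heegaard genus of the examples}\label{Sgenus}

\begin{lemma}\label{LgV}
$g(V)\ge5$.
\end{lemma}

\begin{proof}
Let $B$ be the image of $\pi_1(\partial V)$ in $G$. If $g(V)\le4$, the compression body of a minimal splitting has at most one 1-handle, so $G=\langle B,t\rangle$ for some $t$. We show that this is impossible.

Call a map $Z\to V$ from a graph of spaces \emph{folded} if
\begin{itemize}
\item each vertex space maps $\pi_1$-injectively to $X$ or $P$;
\item each edge space maps to some $A_j$ by a homotopy equivalence;
\item at each vertex, distinct edge spaces mapping to the same $A_j$ carry non-conjugate subgroups.
\end{itemize}
The induced map of trees is then locally injective, hence injective. So $\pi_1(Z)$ injects into $G$. Its image is a proper subgroup if two vertex spaces map to $X$.

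The inclusion $\partial V\to V$ is folded. Thus $\partial V$ is incompressible, $G$ is freely indecomposable, and the tree of $\partial V$ is a $B$-invariant subtree $T_B\subset T$. Let $T^+$ be the union of the edges of $T$ fixed by a non-trivial element of $B$. It is a $B$-invariant subtree containing $T_B$.

\begin{claim}\label{Cone}
Every $X$-vertex of $T^+$ lies in $T_B$, and $G_e\subset B$ for every edge $e$ of $T^+$.
\end{claim}

Let $e$ be an edge of $T^+$ at a vertex $v$ of $T_B$. Apply Theorem~\ref{Tchar} in $X$ or $P$ to the piece of $\partial V$ at $v$ and a slightly shrunken copy of the annulus at $e$. It shows that $G_e\subset B$, and that $G_e$ is carried by a simple curve in that piece. If $v$ is a $P$-vertex, the piece is a pair of pants, so the curve is peripheral, and $e\subset T_B$ by (a). Thus $T^+$ leaves $T_B$ only at $X$-vertices. By (a), it then stops after one edge. This proves the claim.

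\begin{claim}\label{Ctwo}
$tT^+\cap T^+\ne\emptyset$.
\end{claim}

This is an instance of Weidmann's Nielsen method \cite{W1}. Suppose the trees are disjoint. Let $e_\pm$ be the first edge of the path from $T^+$ to $t^{\pm1}T^+$, and let $T_\pm$ be the half-tree beyond it. If $e_-=be_+$ with $b\in B$, replace $t$ by $tb$, so that $e_-=e_+$.

Put $U=T_+\cup T_-$. The edges $e_\pm$ have trivial stabilizers in $B$, so every non-trivial element of $B$ moves $U$ off itself. We check that $t^n(T-U)\subset U$ for $n\ne0$. If $e_+\ne e_-$, this follows from $t^{\pm1}(T-T_\mp)\subset T_\pm$. If $e_+=e_-$, the endpoint of this edge in $T^+$ is neither fixed by $t$ nor on its axis. The axis or fixed set of $t$ then lies in $U$. By (b) it is also the axis or fixed set of $t^n$, which gives the inclusion. Ping-pong now yields $G=B*\Z$, a contradiction. This proves the claim.

\medskip
So $tq=p$ for some vertices $p,q$ of $T^+$. The group $L=\rho(B)$ has order three and is its own normalizer in $\mathfrak A_4$. By Claim~\ref{Cone}, $\rho(G_e)=L$ for every edge $e$ of $T^+$.

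\medskip\noindent\textbf{Case (1).} $p$ and $q$ are $P$-vertices.

The groups $\rho(G_p)$ and $\rho(G_q)$ have order three, so both equal $L$. Hence $\rho(t)$ normalizes $L$ and $\rho(G)=L$, a contradiction.

\medskip
In the other cases $p$ and $q$ are $X$-vertices of $T_B$. Then $\langle B,t\rangle$ is carried by $\partial V$ together with a path $\lambda$ in $X$ whose ends lie in $R_0\cup R_1\cup R_2$.

\medskip\noindent\textbf{Case (2).} $\lambda$ joins $R_1$ to $R_2$.

The space $R_1\cup\lambda\cup R_2$ carries two conjugates of $x$. If they commute, they generate the same maximal cyclic group. Then $t$ conjugates the stabilizer of one edge of $T_B$ to that of another, and again $\rho(t)$ normalizes $L$. If they do not commute, they form a free basis by Lemma~\ref{LX}(3). Then $\partial V\cup\lambda\to V$ is folded and has two vertex spaces over $X$. Either way $\langle B,t\rangle\ne G$.

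\medskip\noindent\textbf{Case (3).} One of $R_1,R_2$, say $R_2$, contains neither end of $\lambda$.

Let $S=S_1\cup A_1\cup S_2$. This 4-holed sphere is incompressible in $P$, because it misses $c_2$. Form $Z$ from $X$, $S$ and a separate copy $R_2'$ of $R_2$ as follows. Attach $S$ to $X$ along $A_1$ and along the circles $A_2\cap R_1$ and $A_3\cap R_0$. Attach $R_2'$ to the other two circles of $\partial S$.

The map $Z\to V$ is folded and has two vertex spaces over $X$. Since $\partial V\cup\lambda\to V$ factors through it, $\langle B,t\rangle\ne G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Texample}]
Write $d(\cdot)=\dim H_1(\cdot\,;\Z/3)$. Along with the $M_n$, we construct compact irreducible manifolds $Z_n$, $n\ge0$. Each has connected boundary of genus three, contains no incompressible torus, and satisfies:
\begin{itemize}
\item $g(Z_n)\ge3n+3$ and $d(Z_n)\ge2n+3$;
\item $\pi_1(Z_n)$ is generated by its boundary subgroup and $2n$ more elements.
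\end{itemize}
Let $Z_0$ be the genus three handlebody.

Given $Z_n$, glue $V$ to it so that the kernels of the two inclusions on $H_1(\partial V;\Z/3)$ coincide. This is possible because the mapping class group is transitive on Lagrangian subspaces. Compose the gluing map with a high power of a pseudo-Anosov map as in Theorem~\ref{Tamal}, choosing a power that acts trivially mod 3. The resulting manifold $M_{n+1}$ is irreducible and atoroidal, and
$$g(M_{n+1})\ge5+(3n+3)-3=3n+5,\qquad d(M_{n+1})\ge4+(2n+3)-3=2n+4.$$
Atoroidal Seifert fibered spaces have genus at most two, so $M_{n+1}$ is hyperbolic by geometrization.

Let $Q=M_{n+1}-\Int H$. By Lemma~\ref{Lrank},
\begin{equation}\label{Erel}
\pi_1(Q)\text{ is generated by its boundary subgroup and }2n+2\text{ more elements.}
\end{equation}
Thus $r(M_{n+1})=2n+4$. It also follows that any genus two handlebody in $M_{n+1}$ whose exterior satisfies \eqref{Erel} carries a 2-dimensional subspace of $H_1(M_{n+1};\Z/3)$. Such a handlebody lies in no ball or solid torus. In particular its exterior is irreducible.

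Suppose $Q$ contains an incompressible torus. It compresses in $M_{n+1}$. It bounds no solid torus there, since that solid torus would have to contain $H$. So it bounds a non-trivial knot exterior which lies in a ball and misses $H$. Replace this knot exterior by a solid torus whose meridian is the longitude of the knot. This does not change $M_{n+1}$. It replaces $Q$ by its image under a degree one pinch, which preserves \eqref{Erel} and is not $\pi_1$-injective.

By Rong's theorem \cite{R}, an infinite sequence of degree one maps of closed 3-manifolds eventually consists of homotopy equivalences. Applied to the doubles, this shows that the pinching stops. So we may assume that $Q$ contains no incompressible torus.

Let $Z_{n+1}$ be $Q$ with a 1-handle attached. Filling in a handlebody increases neither $g$ nor $d$, and genus is additive under boundary connected sum \cite{CG}. Hence $g(Z_{n+1})\ge3n+6$ and $d(Z_{n+1})\ge2n+5$. Together with \eqref{Erel}, this completes the induction.
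\end{proof}

\section{Domains over $M$}\label{Sdomain}

From now on $M=\Hy^3/\Gamma$ is closed and has rank $r$. A \emph{domain} is a connected Hausdorff 3-manifold $E$ without boundary, with a local homeomorphism $\pi\colon E\to M$ and the pulled back metric. Open convex subsets of $\Hy^3$ are domains. Maps of domains commute with $\pi$, so they are local isometries. We often use \emph{uniqueness of lifts}: two lifts to $E$ of a map from a connected space to $M$ coincide if they agree at one point.

\begin{lemma}\label{Lfold}
Let $W$ be a connected space obtained from finitely many domains by identifying finitely many pairs of points, the two points of each pair having the same image in $M$. There are a domain $E$ and a map $W\to E$ over $M$ through which every lift of $W$ to a domain factors. The map $\pi_1(W)\to\pi_1(E)$ is onto.
\end{lemma}

\begin{proof}
Let $U$ be the disjoint union of the given domains. Consider the equivalence relations on $U$ that contain the given pairs and are unions of components of the manifold $U\times_MU$. Let $E$ be the quotient by the smallest one. The relation is open in $U\times_MU$, so $U\to E$ and $E\to M$ are local homeomorphisms. The relation is closed, so $E$ is Hausdorff. Any lift of $W$ to a domain defines a relation of the same kind, which gives the factorization.

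Finally, $W$ lifts to the cover of $E$ determined by the image of $\pi_1(W)$. By the factorization property this cover has a section, so it is trivial.
\end{proof}

We call $E$ the \emph{fold} of $W$. To \emph{attach} an open convex set to a domain at a point is to take the fold of their one-point union. This is surjective on fundamental groups.

We use sets of finite perimeter as in \cite{Ma}, and identify such a set with its closed support. Let $f\colon E\to E'$ be a map of domains and $N\subset E$ a relatively compact set of finite perimeter. Let $m(y)$ be the number of points of $N$ over $y\in E'$. The derivative of $m$ is the push-forward of that of $1_N$, so the coarea formula gives
\begin{equation}\label{Epush}
\Per(f(N))\le\sum_{k\ge1}\Per(\{m\ge k\})=\int|Dm|\le\Per(N).
\end{equation}

Fix $\eta>0$ smaller than the injectivity radius of $M$. We consider triples $(E,O,D)$ in which $O\subset D\subset E$ are finite unions of images of compact convex subsets of $\Hy^3$, and $O$ is a connected union of closed $\eta$-balls. Among the sets between $O$ and $D$ there are some of least perimeter. They are closed under unions, because
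\begin{equation}\label{Esub}
\Per(N\cup N')+\Per(N\cap N')\le\Per(N)+\Per(N').
\end{equation}
Hence there is a largest one, which we call the \emph{minimizer} $N$ of the triple. It is connected: an open and closed part missing $O$ could be discarded.

\begin{lemma}\label{Lmono}
Let $f\colon E\to E'$ be a map of domains with $f(O)\subset O'$ and $f(D)\subset D'$. Then the minimizers satisfy $f(N)\subset N'$.
\end{lemma}

\begin{proof}
Put $Z=f^{-1}(N')$ and $U=N-Z$. Let $a(U)$ be the area of the common reduced boundary of $U$ and $Z$. Adding $U$ to $Z$ changes its perimeter by $\Per(U)-2a(U)$. Since $O\subset N\cap Z$, we have $\Per(N\cap Z)\ge\Per(N)$. So \eqref{Esub}, applied in a relatively compact neighborhood of $N$, gives $\Per(U)\le2a(U)$.

Let $U_k\subset D'-N'$ be the set of points with at least $k$ preimages in $U$, and let $a(U_k)$ be the area of its common reduced boundary with $N'$. The map $f$ is a local isometry and $Z=f^{-1}(N')$, so taking outer traces along $\partial N'$ gives $\sum a(U_k)=a(U)$. By \eqref{Epush},
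$$\sum_k\bigl(\Per(U_k)-2a(U_k)\bigr)\le0.$$
Each term equals $\Per(N'\cup U_k)-\Per(N')\ge0$, so each term vanishes. Thus $N'\cup U_1$ has least perimeter. Since $N'$ is the largest such set, $U_1$ is null.
\end{proof}

\begin{lemma}\label{Lreg}
There is a universal $c>0$ with the following property, for $\delta$ small in terms of $\eta$. Suppose $x\in N$ is the center of a hyperbolic ball of radius $\delta/2$ contained in $D$. Then $N$ has volume at least $c\delta^3$ in this ball. If $x\in\partial N$, then near $x$ the set $N$ is bounded by a graph over a disk of radius $c\delta$. The graph is of class $W^{2,p}$ for all $p<\infty$, and its $C^{1,1/4}$ norm is uniformly bounded after rescaling by $1/\delta$.
\end{lemma}

\begin{proof}
Let $b$ be an $\eta$-ball and $\Lambda=\Per(b)/\vol(b)$. For any set $Z$, the isoperimetric inequality gives $\Per(Z\cap b)\ge\Lambda\vol(Z\cap b)$. By \eqref{Esub}, $\Per(Z\cup b)\le\Per(Z)+\Lambda\vol(b-Z)$. Exhaust $O$ by countably many balls. For every $Z\subset D$ we get
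$$\Per(N)\le\Per(Z\cup O)\le\Per(Z)+\Lambda\vol(N-Z).$$
Thus $N$ is a $\Lambda$-minimizer of perimeter in the interior of $D$. The assertions are the standard density and regularity estimates for $\Lambda$-minimizers in dimension three \cite[Part III]{Ma}. The $W^{2,p}$ regularity follows because the mean curvature is bounded by $\Lambda$.
\end{proof}

\section{The construction of the sweepout}\label{Ssweep}

Fix $\epsilon>0$. We choose a complex $Y$, then $\eta$, and then $\delta\ll\eta$.

Let $\gamma_1,\dots,\gamma_r$ generate $\Gamma$, and let $o$ be a point on the axis of $\gamma_1$. The segments $[o,\gamma_io]$ give a map to $M$ from a rose $Y_0$ whose first petal is a closed geodesic. Simplices below are geodesic simplices of $\Hy^3$, possibly degenerate.

\begin{lemma}\label{LY}
There are complexes $Y_0\subset Y_1\subset\dots\subset Y_l=Y$ and a surjection $Y\to M$ extending the given map, with the following property. Each $Y_i$ is obtained from $Y_{i-1}$ by adding a simplex $\sigma_i$ of boundary area less than $\epsilon/2$. It is attached along a connected union of its edges that contains all its vertices and maps into the edges of $Y_{i-1}$.
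\end{lemma}

Here the boundary area of a triangle is twice its area.

\begin{proof}
Suppose $[a,b]$ and $[b,c]$ are consecutive geodesic segments in the edges already present. Subdivide $[b,c]$ finely by points $b=c_0,\dots,c_k=c$. Add the triangles $ac_jc_{j+1}$ in turn, along $[a,c_j]\cup[c_j,c_{j+1}]$. This makes $[a,c]$ an edge. By repeating the operation we can straighten any path that runs in the edges.

Call a point of $\Hy^3$ \emph{reachable} if, after finitely many straightenings, it is the end of the development from $o$ of such a path starting at the base point. The reachable set contains $\Gamma o$ and is convex, so it is all of $\Hy^3$.

Cover a fundamental domain by finitely many small tetrahedra. For each one, reach its four vertices, straighten the paths from one vertex to the other three, and add the tetrahedron along these three edges.
\end{proof}

By induction, every vertex of $Y_i$ is either the base point, which lies on a closed geodesic, or an interior point of an edge of $Y_i$.

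Let $\sigma^\eta$ be the closed $\eta$-neighborhood of $\sigma$ in $\Hy^3$. Let $\mathcal C$ be the following finite family of surfaces: the cylinder of radius $\eta$ around each edge of $Y$, and the two surfaces at normal distance $\eta$ over each triangular face. The second fundamental form $\mathrm{II}$ has determinant 1 on the cylinders, whose total area is $O(\eta)$. It has determinant $\tanh^2\eta$ on the other surfaces. Choose $\eta$ so small that
\begin{equation}\label{Econtact}
\int_{\mathcal C}\det\mathrm{II}<\epsilon.
\end{equation}
We also require each $\sigma_i^\eta$, and the $r$ petal neighborhoods taken together, to have perimeter and volume less than $\epsilon$.

Given $\delta$, fix a finite $\delta/4$-dense subset of $M$, the \emph{net}. A \emph{state} consists of a domain $E$, a lift of some $Y_i$ to $E$, and finitely many \emph{marked balls}, which are lifts of closed $\delta$-balls centered at net points. The $\eta$-neighborhood of each petal and simplex of $Y_i$ will lift along with it. Let $O$ be the union of the images of these neighborhoods, let $D$ be the union of $O$ and the marked balls, and let $N$ be the minimizer. The state is \emph{saturated} if every point of $N$ lies in the concentric $\delta/2$-ball of a marked ball.

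For the initial state, take the open $(\eta+\delta)$-neighborhoods of the $r$ segments, identify the $2r$ endpoints, and fold. No balls are marked. We then repeat the following steps, and stop as soon as $\vol(M-\pi(N))\le\epsilon$.

\medskip\noindent\textbf{Step A}, used if the state is saturated. Attach the open $(\eta+\delta)$-neighborhood of the next simplex $\sigma_{i+1}$ at one point of its attaching set. By uniqueness of lifts, $Y_{i+1}$ lifts to the new domain.

\medskip\noindent\textbf{Step B}, used otherwise. Choose finitely many points of $N$, the \emph{anchors}, so that each point of $N$ is joined to an anchor by a path in $E$ shorter than $\delta/4$. At each anchor $x$ attach the open $2\delta$-ball centered at $\pi(x)$. Inside it, mark the $\delta$-ball around a net point within $\delta/4$ of $\pi(x)$. Every point of the old minimizer now lies within $\delta/2$ of the center of a marked ball.

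\medskip
By Lemma~\ref{Lfold}, $\pi_1(E)$ is always generated by $r$ elements. By Lemma~\ref{Lmono}, each minimizer maps into the next. By \eqref{Epush}, Step B does not increase $\Per(N)$, and Step A increases it by less than $\epsilon$.

\begin{lemma}\label{Larea}
If $\delta$ is small enough in terms of $\eta$, then every saturated state of the process satisfies $\Per(N)\le4\pi(r-1)+\epsilon$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lreg}, $N$ is a compact manifold in the interior of $D$. We may assume that $\Sigma=\partial N$ is not empty. Away from $O$ it is a stable minimal surface.

\begin{claim}\label{Cflat}
Given $\ell$, if $\delta$ is small enough, the unit normal varies by less than $1/\ell$ on each intrinsic ball of radius $\ell\delta$ in $\Sigma$.
\end{claim}

Otherwise take counterexamples with $\delta\to0$ and $\eta$ fixed, and rescale by $1/\delta$ at the centers of the bad balls. By Lemma~\ref{Lreg}, a subsequence converges locally in $C^1$ to a complete connected immersed minimal surface in $\mathbb R^3$ that is not flat.

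Suppose points of $\Sigma\cap O$ stay at bounded intrinsic distance from the centers. At such a point $N$ contains a tangent $\eta$-ball. The limit then touches a plane from one side, so it is flat by the maximum principle and analyticity. If there are no such points, the surfaces are stable and minimal on intrinsic balls whose radii tend to infinity. The limit is then flat by Schoen's curvature estimate \cite{Sc}. This proves the claim.

\begin{claim}\label{Cretract}
$N$ is a retract of $E$.
\end{claim}

Take $\ell$ large. Smoothing the outer normal at scale $\ell\delta$ gives a nearly normal unit field $\nu$ along $\Sigma$ with $|\nabla\nu|=O(1/\ell\delta)$. The map $(x,s)\mapsto\exp(s\nu(x))$ immerses $\Sigma\times[0,10\delta)$ in $M$, nearly isometrically for the product metric. Adding this collar to $N$ abstractly gives a domain $N^c$ that retracts to $N$. Every path in $M$ shorter than $3\delta$ lifts to $N^c$ from any point of $N$ over its initial point.

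The $\eta$-neighborhoods of the petals and simplices used so far map to $O\subset N$. So their $(\eta+\delta)$-neighborhoods lift to $N^c$. We show by induction that each domain $E_t$ of the process, up to and including $E$, maps to $N^c$ preserving base points. For the initial domain this follows from Lemma~\ref{Lfold}.

Suppose $E_t$ maps to $N^c$. Its minimizer $N_t$ is connected, and maps into $N$ by Lemma~\ref{Lmono}. By uniqueness of lifts, the two maps $N_t\to N^c$ agree. The next step attaches convex sets at points of $N_t$. These points map into $N$, and we have just seen that the attached sets lift to $N^c$ there. Lemma~\ref{Lfold} gives a map $E_{t+1}\to N^c$.

We obtain a map $E\to N^c$ that is the identity on $N$. This proves the claim.

\medskip
Consequently $b_1(N)\le r$, and $\chi(\Sigma)=2\chi(N)\ge2-2r$.

Next we show that $\Sigma\cap O$ lies in the image of $\mathcal C$. A point $x\in\Sigma\cap O$ comes from $\partial\sigma^\eta$ for some petal or simplex $\sigma$. Let $y$ be the nearest point of $\sigma$. If $y$ is not a vertex, then $x$ lies on $\mathcal C$. If $y$ is a vertex, then it lies in the interior of an edge or on the closed geodesic. The segment $[y,x]$ is orthogonal to that geodesic, since otherwise $x$ would be interior to $O$. So $x$ lies on the corresponding cylinder.

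The second fundamental forms of $\Sigma$ and of a smooth surface agree, up to sign, almost everywhere on their intersection. Off $O$ we have $\det\mathrm{II}\le0$, since $\Sigma$ is minimal there. The Gauss--Bonnet formula holds for $W^{2,p}$ surfaces by smoothing. With \eqref{Econtact} it gives
$$\area(\Sigma)=-2\pi\chi(\Sigma)+\int_\Sigma\det\mathrm{II}\le4\pi(r-1)+\epsilon.\qedhere$$
\end{proof}

\begin{lemma}\label{Lstop}
The process stops.
\end{lemma}

\begin{proof}
If all the simplices have been used, then $\pi(N)=M$. So if the process does not stop, it eventually uses only Step B.

The multiplicity function of $N\to M$ has bounded total variation by \eqref{Epush}, and it vanishes on a set of volume greater than $\epsilon$. The Poincar\'e inequality on $M$ therefore bounds $\vol(N)$. Anchors remain in $N$, so by Lemma~\ref{Lreg} each marked ball contains volume at least $c\delta^3$ of $N$. Marked balls over the same net point are equal or disjoint. Hence the number of distinct marked balls is bounded.

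It follows that there is a time $t_0$ such that every marked ball eventually coincides with one present at time $t_0$. Call these balls, and the convex sets making up $O$, the \emph{old pieces}. Two compact convex subsets of $\Hy^3$ overlap modulo $\Gamma$ in finitely many convex sets. By uniqueness of lifts, each overlap is identified entirely or not at all. So there is a time $t_1\ge t_0$ after which no further points of old pieces are identified.

At time $t_1$, let $x\in N$ lie in an old piece. After the next step, $x$ is within $\delta/2$ of the center of a marked ball. Eventually that ball is an old ball, so $x$ was already within $\delta/2$ of the center of an old ball at time $t_1$. Thus the old pieces meet $N$ in a set that is both open and closed in $N$. Since $N$ is connected, the state at time $t_1$ is saturated, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsweep}]
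List the sets $\Omega=\pi(N)$ in order, preceded by $\emptyset$ and followed by $M$. They are nested. By Lemma~\ref{Larea} and \eqref{Epush}, their perimeters are at most $4\pi(r-1)+2\epsilon$. The first and last volume increments are at most $\epsilon$.

Consider one step, from $\Omega$ to $\Omega'$. Call $y\in M$ \emph{dense} if $\vol(\Omega\cap B(y,\delta))\ge c\delta^3$. The images of earlier anchors are dense by Lemma~\ref{Lreg}, and so are the points of $\pi(O)$ if $c$ is small. Hence $\pi(D)$ lies within $2\delta$ of the dense points. New anchors lie in $D$. So $\Omega'$ lies within $4\delta$ of the dense points, apart from the image of at most one $\sigma_i^\eta$.

For dense $y$, the Poincar\'e inequality gives
$$\vol(B(y,5\delta)-\Omega)\le C_1\delta\Per(\Omega;B(y,5\delta)).$$
Summing over a maximal $\delta$-separated set of dense points, we get $\vol(\Omega'-\Omega)\le\epsilon+C_2\delta\Per(\Omega)$, with $C_1,C_2$ universal. For small $\delta$ this is at most $2\epsilon$. Since $\epsilon$ was arbitrary, the theorem follows.
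\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cgeom}]
Let $\epsilon\to0$ and use compactness for sets of bounded perimeter. We obtain a set of perimeter at most $4\pi(r-1)$ that bisects the volume of $M$, and another that bisects the volume of a given embedded ball. The first gives (1). The least area needed to bisect a ball is that of an equatorial disk, $2\pi(\cosh R-1)$; see \cite{BCW}. This gives (2).

Congruence covers have Cheeger constants bounded away from zero \cite{Cl}. By (1), their ranks grow linearly in the degree. For a nested normal tower with trivial intersection, the associated profinite action has cost equal to one plus the rank gradient \cite{AN}. So $\Gamma$ has a free action of cost greater than one. On the other hand, $M$ virtually fibers \cite{Ag}, so $\Gamma$ has cost one; see \cite{AN}. This gives (3).
\end{proof}

\section{Bounding Heegaard genus}\label{Sbound}

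\begin{proof}[Proof of Theorem~\ref{Tbound}(1)]
All implied constants are universal. Fix a small Margulis constant, and remove from $M$ the Margulis tubes of radius at least one. What remains is a manifold with boundary of uniformly bounded geometry. By \cite{Bo}, it has a triangulation whose simplices are uniformly bilipschitz to standard ones, and whose vertices have bounded valence.

Apply Theorem~\ref{Tsweep} with $\epsilon<1$ smaller than a quarter of the volume of each tetrahedron. Let $K_j$ be the set of tetrahedra having at least half their volume in $\Omega_j$. If a tetrahedron in $K_j$ shares a face with one outside $K_j$, the relative isoperimetric inequality puts a definite amount of the perimeter of $\Omega_j$ in their union. A tetrahedron in $K_{j+1}-K_j$ has between a quarter and a half of its volume in $\Omega_j$, so it too contains a definite amount. Hence there are $O(r)$ such faces and $O(r)$ such tetrahedra. We can therefore order the tetrahedra so that each initial segment shares $O(r)$ faces with the rest. Call these the \emph{interface faces}.

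Add the tetrahedra in this order, each preceded by its missing vertices, edges and faces. Each simplex adds one handle to a regular neighborhood in $M$. As soon as all tetrahedra meeting a tube are present, fill the tube with a 2-handle and a 3-handle.

At any stage, a tube that has been touched but not filled is adjacent to an interface face or to the current tetrahedron. So there are $O(r)$ such tubes. The boundary of the neighborhood consists of $O(r)$ cells near the interface faces and the current tetrahedron, together with sub-surfaces of $O(r)$ tori having $O(r)$ boundary circles in all. Its total genus is thus $O(r)$, and Theorem~\ref{Tthin} applies. If $M$ is non-Haken, there are no thin levels and we obtain a Heegaard splitting.
\end{proof}

It remains to bound the number of thin levels. The next lemma is a variant of Linnell's accessibility inequality \cite{Ln}. The method, folding with exponential weights, follows Weidmann \cite{W2} and Hill \cite{Hi}.

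\begin{lemma}\label{Lcount}
Let $F_1,\dots,F_n$ be disjoint closed connected two-sided incompressible surfaces in $M$, each of genus at most $w$. If no complementary piece is a product, then $n\le(r-1)8^w$.
\end{lemma}

\begin{proof}
Call a subgroup of $\pi_1(F_i)$ \emph{geometric} if it is trivial, maximal cyclic, or the group of an essential sub-surface. Geometric subgroups are closed under taking roots. A non-cyclic subgroup $J$ is geometric exactly when the interior of the convex hull of its limit set in $\Hy^2$ is disjoint from its translates by elements outside $J$. Both properties pass to intersections, so any intersection of geometric subgroups is geometric.

Along a strictly increasing chain of non-cyclic geometric subgroups, the number of interior curves in a pants decomposition strictly increases. This number lies between 0 and $3w-3$. Hence a chain of geometric subgroups has at most $3w$ terms.

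Let $T$ now be the tree dual to the $F_i$. The pointwise stabilizer of a path $e_1,\dots,e_k$ is geometric in $\Gamma_{e_1}$. Indeed, by induction the stabilizer of $e_2,\dots,e_k$ is geometric in $\Gamma_{e_2}$. Intersect it with $\Gamma_{e_1}\cap\Gamma_{e_2}$ and transfer the result to $\Gamma_{e_1}$ by the homeomorphism of Theorem~\ref{Tchar}. It follows that the pointwise stabilizer of any set of edges containing $e$ is geometric in $\Gamma_e$.

For $J\le\Gamma$, let $\Fix(J)$ be the set of edges fixed by $J$. If it is empty, put $\omega(J)=0$. Otherwise put $\omega(J)=2^k$, where $k$ is the largest length of a chain
$$\Fix(J)\supsetneq\Fix(J_1)\supsetneq\dots\supsetneq\Fix(J_k)\ne\emptyset.$$
By the above, $\omega\le8^w$. Enlarging $J$ does not increase $\omega(J)$. Moreover,
\begin{equation}\label{Esuper}
\omega(J)+\omega(J')\le\omega(K)+\omega(\langle J,J'\rangle)\qquad\text{whenever }K\le J\cap J'.
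\end{equation}
Indeed, equality holds if $\Fix(J)$ or $\Fix(J')$ equals $\Fix(K)$. Otherwise each term on the left is at most $\omega(K)/2$.

Let $\mathcal G$ be a connected $\Gamma$-graph with finite quotient, with an equivariant map to $T$ taking edges to edges. Put
$$\kappa(\mathcal G)=\sum_e\omega(\Gamma_e)-\sum_v\omega(\Gamma_v),$$
where the sums run over the orbits of edges and of vertices of $\mathcal G$. A suitably subdivided Cayley graph is such a graph, and it has $\kappa\le(r-1)8^w$. Since no piece is a product, no vertex group of $T$ fixes an edge. So the action on $T$ is minimal, and $\kappa(T)\ge n$.

A \emph{fold} equivariantly identifies two edges $e,e'$ that have the same initial vertex and the same image in $T$, together with their terminal vertices $u,u'$. Any two edges or vertices with the same image become equal after finitely many folds along a path joining them. The stabilizers in $T$ are finitely generated, so finitely many folds turn the Cayley graph into $T$. It suffices to show that a fold does not increase $\kappa$.

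Let $K,K',J,J'$ be the stabilizers of $e,e',u,u'$. If $e'=\gamma e$, the fold replaces $K$ and $J$ by $\langle K,\gamma\rangle$ and $\langle J,\gamma\rangle$, and \eqref{Esuper} is the required inequality. If $e$ and $e'$ are in different orbits, put $K''=\langle K,K'\rangle$. Apply \eqref{Esuper} to the pairs $(J,K'')$, $(J',K'')$ and $(\langle J,K''\rangle,\langle J',K''\rangle)$, with common subgroups $K$, $K'$ and $K''$. Adding, we get
$$\omega(J)+\omega(J')-\omega(\langle J,J'\rangle)\le\omega(K)+\omega(K')-\omega(K'').$$
The right side is the decrease in the edge sum. If $u$ and $u'$ are in different orbits, the left side is the decrease in the vertex sum. If they are in one orbit, the vertex sum decreases by at most $\omega(J)$, which is at most the left side. So $\kappa$ does not increase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tbound}(2)]
Take the components of the thin levels given by part (1). They have genus at most $w=O(r)$, and each complementary piece has a Heegaard surface of genus at most $w$. While there are at least two surfaces and some piece is a product, delete one surface bounding that piece. This only adds a collar to a neighboring piece. By Lemma~\ref{Lcount}, we end with $n\le(r-1)8^w$ surfaces and at most $n+1$ pieces.

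Neighborhoods of these surfaces and of the Heegaard surfaces of the pieces can be built with at most $2w(2n+1)$ 1-handles. Join each side of each of the $n$ surfaces to the adjacent Heegaard surface by a vertical 1-handle. The rest of $M$ is a union of handlebodies, which are added using 2-handles and 3-handles. Hence $g(M)\le2w(2n+1)+2n$, which is at most $C^r$ for a universal $C$.
\end{proof}

\section{Some open questions}\label{Sopen}

Let $f(r)$ be the largest Heegaard genus of a closed orientable hyperbolic 3-manifold of rank at most $r$. We have shown that $f(r)$ is finite, and that
$$3\lfloor r/2\rfloor-1\le f(r)\le C^r\qquad(r\ge4).$$

\begin{question}
Does $f$ grow linearly?
\end{question}

The exponential enters only through Lemma~\ref{Lcount}. By Theorem~\ref{Tbound}(1), a sequence with $g/r\to\infty$ must contain a growing number of disjoint, non-parallel incompressible surfaces of genus $O(r)$.

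The proof of Theorem~\ref{Texample} suggests a relative version of the problem.

\begin{question}
Suppose $\pi_1(W)$ is generated by the group of a boundary component $F$ and $k$ more elements. Can $W$ be built from $F\times I$ using $O(k)$ 1-handles, whatever the genus of $F$?
\end{question}

For $W=V-\Int H$ we have $k=2$, and at least three 1-handles are needed.

\begin{question}
Is there a closed hyperbolic 3-manifold of rank two or three whose genus exceeds its rank?
\end{question}

\end{document}
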